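\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\Db}{D^b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
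\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{setting}[subsection]{Setting}
\numberwithin{equation}{section}

\begin{document}

\title[Del Pezzo surfaces over arbitrary fields]{Admissible subcategories of del Pezzo surfaces\\ over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the semiorthogonal decompositions of the derived category of a del Pezzo surface over an arbitrary field. Every decomposition has a refinement with indecomposable components, and any two decompositions with indecomposable components are related by mutations. In particular, these categories have the Jordan--H\"older property and contain no phantoms. As an application we prove a conjecture of Auel and Bernardara: on a del Pezzo surface of Picard rank one and degree at most four, the orthogonal to the structure sheaf is indecomposable. The classification also holds for decompositions invariant under any group of automorphisms.
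\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A semiorthogonal decomposition cuts the derived category of a variety into admissible subcategories. One would like to cut as far as possible and treat the resulting pieces as composition factors, for instance in order to obtain obstructions to rationality \cite{Kuz16}. In general this does not work. The Jordan--H\"older property fails \cite{BBS,Kuz13}, and the blow-up of the plane in ten general points has both a full exceptional collection and a phantom subcategory \cite{Krah}.

For del Pezzo surfaces there is more hope. Over an algebraically closed field of characteristic zero, Pirozhkov \cite{Pir} classified the admissible subcategories of $\Db(\P^2)$ and proved that del Pezzo surfaces have no phantoms. He asked for a classification on all del Pezzo surfaces.

The link with rationality appears when the field is not closed, and then exceptional objects no longer suffice. Auel and Bernardara \cite{AB} showed that the derived category of a del Pezzo surface of Picard rank one and degree at most four is not built from derived categories of simple algebras. They conjectured that its subcategory $\O^\perp$ has no semiorthogonal decompositions at all \cite[Conj.~5.6]{AB}. Elagin \cite{Ela} proved this in degree four over perfect fields of characteristic different from two. Elagin, Schneider and Shinder \cite{ESS} used the minimal model program to construct a canonical mutation class of decompositions for every surface over a perfect field. These results leave open which other decompositions exist.

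We show that on a del Pezzo surface there are no others. Call a semiorthogonal decomposition \emph{complete} if its components are nonzero and cannot be decomposed further.

\begin{theorem}\label{thm:main}
Let $S$ be a smooth del Pezzo surface over an arbitrary field. Every semiorthogonal decomposition of $\Db(S)$ can be refined to a complete one, and any two complete decompositions are related by a sequence of mutations.
\end{theorem}

Thus $\Db(S)$ has the Jordan--H\"older property, and every admissible subcategory is generated by some components of a mutation of one fixed decomposition. The components are as follows.

\begin{theorem}\label{thm:factors}
Let $S \to S_0$ be a birational morphism from a del Pezzo surface to a minimal smooth surface. With at most one exception, the components of a complete decomposition of $\Db(S)$ are derived categories of finite-dimensional division algebras. The exception occurs if and only if $K_{S_0}^2 \le 4$. It is equivalent to $\O_{S_0}^\perp$ if $S_0$ has Picard rank one, and otherwise to the kernel of $\pi_*$ for a conic bundle $\pi$ on $S_0$. Every nonzero admissible subcategory of $\Db(S)$ has nonzero Grothendieck group.
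\end{theorem}

In particular we obtain the conjecture of Auel and Bernardara, in a stronger form.

\begin{corollary}\label{cor:AB}
Let $S$ be a del Pezzo surface of Picard rank one and degree at most four over an arbitrary field. The only admissible subcategories of $\Db(S)$ other than $0$ and $\Db(S)$ are $\langle \omega_S^i \rangle$ and $\langle \omega_S^i \rangle^\perp$ for $i \in \Z$. All of them are indecomposable.
\end{corollary}

We work over the algebraic closure and classify the decompositions invariant under a group of automorphisms, which may act on the base field (Theorem~\ref{thm:equivariant}). So the same results hold for $G$-surfaces.

As in \cite{Pir}, the starting point is Addington's theorem \cite{Add} that an admissible subcategory induces an autoequivalence of an anticanonical curve. We record how this autoequivalence moves the phases of stable objects. Phases never decrease, and the whole derived category increases them by at most two. It follows that all components of a decomposition, except possibly one, move some phase by less than one. Such components behave like derived categories of quivers. The remaining component is identified by minimizing the ranks of the others.

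Several ingredients are borrowed. Exceptional objects on del Pezzo surfaces were described by Kuleshov and Orlov \cite{KO}, who also proved that mutations act transitively on full exceptional collections. Blocks and their Markov-type equations are due to Karpov and Nogin \cite{KN}. Minimizing ranks by mutations is the method of \cite{Per,Kuz17}. The reduction to simple objects in Section~\ref{sec:blocks} is modelled on the hereditary case \cite{CB,Rin}. The final step compares the decompositions attached to different extremal contractions. Over perfect fields such a comparison is carried out in \cite{ESS}; we prove the version we need.

\medskip
\textbf{Structure of the paper.}
Section~\ref{sec:prelim} collects standard facts. In Section~\ref{sec:anticanonical} we study the action on phases and divide admissible subcategories into narrow and wide ones. Narrow subcategories are treated in Section~\ref{sec:blocks}. In Section~\ref{sec:minimal} we bring an arbitrary complete decomposition into one of three simple forms. The main theorems are proved in Section~\ref{sec:classification}.

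\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notation}
Functors are derived. Subcategories are full, triangulated and closed under direct summands. Until Subsection~\ref{ssec:fields} we work in the following situation.

\begin{setting}\label{set}
The field $\Bbbk$ is algebraically closed, of any characteristic, and $X$ is a smooth del Pezzo surface over $\Bbbk$, with canonical bundle $\omega = \O(K)$ and degree $d = K^2$. A group $\Gamma$ acts on the scheme $X$ by automorphisms, which need not be $\Bbbk$-linear. We put $\rho = \rk \Pic(X)^\Gamma$.
\end{setting}

A subcategory is \emph{invariant} if it is preserved by $\gamma^*$ for all $\gamma \in \Gamma$. A \emph{decomposition} of an invariant admissible subcategory means a semiorthogonal decomposition with invariant components. The words \emph{indecomposable} and \emph{complete} refer to such decompositions.

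A \emph{mutation} replaces two adjacent components $\langle \mA, \mB \rangle$ by $\langle \mB', \mA \rangle$ or $\langle \mB, \mA' \rangle$ with the same span. Mutation functors are equivalences commuting with each $\gamma^*$, so mutations preserve completeness. We use two facts from \cite{BK}. Mutating the first component of a decomposition of $\Db(X)$ through all the others tensors it by $\omega^{-1}$. The Serre functor $S_\mB$ of an admissible subcategory $\mB$ preserves the mutation class of each decomposition of $\mB$.

\subsection{Lattices}
The \emph{degree} of a class in $K_0(X)$ is $-K \cdot c_1$. A \emph{line} is a $(-1)$-curve, and a \emph{conic class} is a class $f \in \Pic X$ of degree two with $f^2 = 0$. Every class of degree one and square $-1$ is the class of a line, and every conic class is the fiber class of a conic bundle $X \to \P^1$. See \cite[Ch.~8]{Dol} for the classical geometry.

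We have $K_0(X) = \Z \oplus \Pic X \oplus \Z$ via $(\rk, c_1, \chi)$, and $\Gamma$ acts on it through a finite group. By Riemann--Roch,
\[
\chi(\alpha,\beta) - \chi(\beta,\alpha) = \rk\alpha \deg\beta - \rk\beta \deg\alpha,
\]
and $\chi(\alpha,\beta) = -c_1(\alpha) \cdot c_1(\beta)$ if both classes have rank zero.

For an invariant admissible subcategory $\mB$, let $\rk_\Gamma \mB$ be the rank of $K_0(\mB)^\Gamma$. Let $N(\mB) \subset K_0(\mB)$ be the lattice of classes whose $\Gamma$-average is zero, with the form $\chi$. The lattice $N(X) := N(\Db(X))$ is the orthogonal to $\Pic(X)^\Gamma$ in $\Pic X$, with the sign of the form changed. In particular $\chi$ is symmetric on it. So for any decomposition $\Db(X) = \langle \mB_1, \dots, \mB_n \rangle$ we have
\begin{equation}\label{eq:lattice}
\rho + 2 = \sum \rk_\Gamma \mB_i, \qquad N(X) = \bigoplus N(\mB_i) \quad \text{(orthogonal sum)}.
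\end{equation}
If $\rho = 1$ and $d = 4,3,2,1$, then $N(X)$ is $D_5, E_6, E_7, E_8$, respectively. If $\rho = 2$ and there is an invariant conic class, then $N(X) = D_{8-d}$. A lattice in this list is orthogonally indecomposable if its rank is at least three, and it is not of type $A$ if its rank is at least four.

The map $(\rk, c_1)$ identifies $K_0(\O^\perp)$ with $\Z \oplus \Pic X$, and
\begin{equation}\label{eq:Operp}
K_0(\O^\perp)_\Q = \{ \rk = \deg = 0 \} \oplus \{ c_1 \in \Q K \}.
\end{equation}
The summands are orthogonal for $\chi$ in both directions. The first one is the radical of the antisymmetrization of $\chi$.

The next lemma is well known \cite{Isk}. We need it for groups that act only on the Picard lattice.

\begin{lemma}\label{lem:cone}
Let a group act on $\Pic X$ by isometries fixing $K$, with invariants of rank at least two. The cone of invariant effective classes is polyhedral. Its extremal rays are spanned by the sums of orbits consisting of disjoint lines and, when the rank is two, by the invariant conic classes.
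\end{lemma}

\begin{proof}
These classes are extremal because they are contracted by a blow-down or a conic bundle. The converse is clear for $d = 8$. For $d \le 7$ the cone is generated by the sums $Z$ of orbits of lines, and an extremal $Z$ has $Z^2 \le 0$. If $Z^2 < 0$, the lines are disjoint. If $Z^2 = 0$, each line meets exactly one other line of the orbit, once. Then $Z$ is a sum of pairwise orthogonal conic classes, which all equal one class $f$ by the Hodge index theorem. As $f$ is extremal, the orbit sum of any component of a fiber is proportional to $f$. These components span $f^\perp$, so the rank is two.
\end{proof}

\subsection{The anticanonical curve}
Fix a smooth anticanonical curve $j\colon E \hookrightarrow X$. It need not be invariant. Such a curve exists in every characteristic. Indeed, blow up $X$ to a del Pezzo surface of degree one, and then blow up the base point of the anticanonical pencil. This gives a genus one fibration with integral fibers. If it were quasi-elliptic, the group $\Pic^0$ of its generic fiber would be torsion, and the surface would have Picard rank two instead of ten. The image of a smooth fiber is the required curve.

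For $M, M' \in \Db(X)$ there is a triangle
\begin{equation}\label{eq:triangle}
\RHom(M', M)^\vee[-2] \to \RHom(M, M') \to \RHom(j^*M, j^*M'),
\end{equation}
whose first term is $\RHom(M, M' \otimes \omega)$. Standard spectral sequences (see \cite[\S 2]{Pir}) give
\begin{gather}
0 \to L_0j^*\mH^i(M) \to \mH^i(j^*M) \to L_1j^*\mH^{i+1}(M) \to 0, \label{eq:restriction} \\
\sum\nolimits_i \dim \Ext^1(\mH^i(M), \mH^i(M)) \le \dim \Ext^1(M, M). \label{eq:mukai}
\end{gather}

We recall the structure of $\Db(E)$; see \cite[Ch.~14--15]{Pol}. An object has a class $(r,e) \in \Z^2$ given by its rank and degree, and the Euler form is $\langle (r,e), (r',e') \rangle = re' - r'e$. The \emph{stable} objects are the shifts of stable bundles and of skyscraper sheaves. They are exactly the objects with endomorphism ring $\Bbbk$, and their classes are primitive. Every indecomposable object is the image of some $\O_E/\mathfrak{m}_x^n$ under an autoequivalence. So it is an $n$-fold self-extension $G_n$ of a stable object $G$, with endomorphism ring $\Bbbk[t]/t^n$. If it is a sheaf, then $\ker t^i = \im t^{n-i} = G_i$.

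The \emph{phase} $\phi \in (0,1]$ of a stable sheaf of class $(r,e)$ is defined by $-e + \sqrt{-1}\,r \in \R_{>0}\exp(\sqrt{-1}\,\pi\phi)$, and the shift $[1]$ adds one to the phase. Skyscrapers have phase one, and the phase of a bundle increases with its slope $\mu = e/r$. We call a real number a \emph{stable phase} if it is the phase of a stable object. Stable phases are dense. If $G, G'$ are stable and $\phi(G) < \phi(G') < \phi(G)+1$, then $\RHom(G,G')$ is nonzero and concentrated in degree zero, while $\RHom(G',G)$ is concentrated in degree one. A nonzero map between stable objects of equal phase is an isomorphism.

An autoequivalence $T$ of $\Db(E)$ acts on $\Z^2$ by an element of $\mathrm{SL}_2(\Z)$, also denoted by $T$. It acts on phases by an increasing homeomorphism $\tau$ of $\R$ with $\tau(\phi+1) = \tau(\phi)+1$. The spherical twist along a stable object of class $v$ and phase $\psi$ acts by $y \mapsto y - \langle v, y \rangle v$. It fixes the phases in $\psi + \Z$ and strictly increases all others.

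\section{Admissible subcategories and anticanonical curves}\label{sec:anticanonical}

The group $\Gamma$ plays no role in this section.

\subsection{Objects without self-extensions}
The results of this subsection are essentially contained in \cite{KO}. We give proofs that work in any characteristic. Since $E$ is ample, a coherent sheaf vanishing near $E$ has finite length.

\begin{lemma}\label{lem:maps}
Let $V, W$ be coherent sheaves on $X$ such that $j^*V$ and $j^*W$ are semistable bundles with $\mu(j^*V) \ge \mu(j^*W)$. Assume that $W$ has no nonzero subsheaf of finite length. Then $\Hom(V,W) \to \Hom(j^*V, j^*W)$ is injective, and $\Ext^2(W,V) = 0$.
\end{lemma}

\begin{proof}
For $n \ge 1$ there are no nonzero maps $j^*V \to j^*(W \otimes \omega^n)$. So a map in the kernel factors through $W(-nE)$ for every $n$. Its image vanishes near $E$, hence is zero. The second claim follows from the first, applied to $W \otimes \omega$, by Serre duality.
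\end{proof}

\begin{lemma}\label{lem:rigid}
Let $M \in \Db(X)$ be indecomposable with $\Ext^i(M,M) = 0$ for $i \ne 0$. Then $M$ is exceptional and $j^*M$ is stable. Up to a shift, $M$ is a vector bundle or a line bundle on a line.
\end{lemma}

\begin{proof}
By \eqref{eq:triangle} the ring $\End(j^*M) = \End(M)$ is local. After a shift, $j^*M$ is a sheaf $G_n$ and $\End(M) = \Bbbk[t]/t^n$. By \eqref{eq:restriction} the sheaves $\mH^i(M)$ with $i \neq 0$ have finite length. A nonzero sheaf of finite length has nontrivial self-extensions, so \eqref{eq:mukai} shows that $M$ is a sheaf. It has no subsheaf $\O_x$, since $M \to \O_x \to M \otimes \omega$ would contradict $\Ext^2(M,M) = 0$.

Suppose that $n \ge 2$. The periodic complex with terms $M$ and differentials $t^i, t^{n-i}$ becomes exact on $E$. By Nakayama's lemma, $\ker t^i = \im t^{n-i}$ near $E$. Put $Q_i = \ker t^i/\ker t^{i-1}$ and $Q = Q_n$. The maps $t\colon Q_{i+1} \to Q_i$ are injective, and they are bijective near $E$. Hence
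\[
[M] = n[Q] + c[\O_x] \quad \text{with } c \ge 0.
\]
If $\rk M = 0$, then $n = \chi(M,M) = -n^2c_1(Q)^2$, which is impossible. Let $\rk M > 0$. The kernel $M'$ of $M \to Q$ restricts to $G_{n-1}$, so $\Ext^2(M,M') = 0$ by Lemma~\ref{lem:maps}. Therefore $\Ext^1(M,Q) = 0$ and $\chi(M,Q) \ge 1$. Now $n = n\chi(M,Q) + c\rk M$ forces $c = 0$. Then $n = n^2\chi(Q,Q)$, again impossible. So $n = 1$.

If $\rk M = 0$, then $c_1(M)$ has degree one and square $-1$, so the pure sheaf $M$ is a line bundle on a line. Otherwise $M$ is locally free near $E$, hence torsion-free. Lemma~\ref{lem:maps} gives $\chi(M^{\vee\vee}, M^{\vee\vee}) \le 1$. This number equals $1 + 2\rk M \cdot \operatorname{length}(M^{\vee\vee}/M)$, so $M$ is locally free.
\end{proof}

The \emph{phase} of an exceptional object $V$ is the phase of $j^*V$. By Lemma~\ref{lem:rigid} it depends only on the rank, the degree and the cohomological position of $V$.

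\begin{lemma}\label{lem:exceptional}
Let $V, W$ be exceptional objects.
\begin{enumerate}
\item If $\phi(V) > \phi(W)$, then $\Hom(V,W) = 0$.
\item If $\phi(V) = \phi(W)$ and $\chi(V,W) = 0$, then $V$ and $W$ are completely orthogonal.
\item If $\phi(V) = \phi(W)$, $\chi(V,W) > 0$ and $\chi(V) = \chi(W)$, then $V \simeq W$.
\end{enumerate}
In particular, an exceptional object is determined up to a shift by its class up to sign.
\end{lemma}

\begin{proof}
Part (1) is obvious unless both objects are bundles in the same degree, and then it follows from Lemma~\ref{lem:maps}. For bundles of equal slope the same lemma gives $\Ext^2(V,W) = 0$. It also shows that a nonzero map $V \to W$ is invertible along $E$, hence everywhere. As $\chi(V,W) = \chi(W,V)$, this gives (2) and (3) for bundles. For torsion sheaves use $\chi(\O_L(a), \O_{L'}(b)) = -L \cdot L'$.
\end{proof}

\subsection{The action on phases}
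Let $\mB \subset \Db(X)$ be admissible, and let $R\colon \Db(E) \to \mB$ be the right adjoint of $j^*|_\mB$. Define $T_\mB$ as the cone of the counit:
\begin{equation}\label{eq:twist}
j^*RG \to G \xrightarrow{\ \eta_G\ } T_\mB G.
\end{equation}

\begin{theorem}[{\cite[Prop.~2.1]{Add}, \cite[\S 4]{HLS}}]
The functor $T_\mB$ is an autoequivalence of $\Db(E)$. If $\mB = \langle \mB_1, \mB_2 \rangle$, then $T_\mB \simeq T_{\mB_1}T_{\mB_2}$.
\end{theorem}

Let $\tau_\mB$ be the action of $T_\mB$ on phases. An exceptional object $V$ gives the spherical twist along $j^*V$. The whole category gives $T_X = (-) \otimes j^*\omega[2]$, so
\begin{equation}\label{eq:total}
\tau_X(\phi) \le \phi + 2, \quad \text{with equality exactly for } \phi \in \Z.
\end{equation}
For $M \in \mB$ the unit $M \to Rj^*M$ has cone $S_\mB M[-1]$, and its restriction to $E$ is a section of the counit. Hence
\begin{equation}\label{eq:serre}
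j^*S_\mB M \simeq T_\mB\, j^*M.
\end{equation}

Call a stable bundle on $E$ \emph{general} if its determinant does not extend to $X$. General bundles of every slope exist, because $\Pic X$ is finitely generated while $\Pic^0 E$ is a nonzero divisible group.

\begin{lemma}\label{lem:nonextension}
Let $G$ be a general stable bundle, and let $G'$ be a stable object with $\phi(G') < \phi(G) - 1$. Then $G \oplus G'$ is not of the form $j^*M$.
\end{lemma}

\begin{proof}
Suppose it is. Let $\mT \subset \mH^1(M)$ be the largest subsheaf supported on $E$. By \eqref{eq:restriction} the sheaf $L_1j^*\mT = L_1j^*\mH^1(M)$ is a quotient of $G$, and $L_0j^*\mT$ embeds into $\mH^1(G')$. The latter is zero or a stable bundle of slope less than $\mu(G)$.

If $\mT \ne 0$, then $L_0j^*\mT$ is a nonzero bundle of slope less than $\mu(G)$. The complex $j^*\mT$ has rank zero and degree $c_1(\mT) \cdot E \ge 0$. So $L_1j^*\mT$ also has positive rank and slope less than $\mu(G)$, contradicting stability. Thus $\mT = 0$. Now \eqref{eq:restriction} gives $j^*\mH^0(M) \simeq G$, and $\det G$ extends to $X$.
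\end{proof}

\begin{proposition}\label{prop:eta}
Let $G$ be a general stable bundle of phase $\phi$. If $\tau_\mB(\phi) < \phi+1$, then $\eta_G \ne 0$. Consequently $\tau_\mB(\psi) \ge \psi$ for all $\psi \in \R$, and $\tau_{\mB'} \le \tau_\mB$ for every admissible $\mB' \subset \mB$.
\end{proposition}

\begin{proof}
Put $C = T_\mB[-1]$. If $\eta_G = 0$, there is a retraction $p\colon j^*RG \to CG$ with fiber $G$. Let $u\colon RG \to RCG$ be the adjoint map, and let $M$ be its fiber. The map $p$ is the composition of $j^*u$ with the counit $j^*RCG \to CG$, whose fiber is $C^2G$. The octahedral axiom gives a triangle $j^*M \to G \to C^2G$. Since $C$ preserves the order of phases, $\phi(C^2G) < \phi(CG) < \phi$. So the second map vanishes, and $j^*M \simeq G \oplus C^2G[-1]$. This contradicts Lemma~\ref{lem:nonextension}.

A nonzero map $G \to T_\mB G$ forces $\tau_\mB(\phi) \ge \phi$. So this inequality holds for all phases of bundles, and by continuity everywhere. Finally, if $\mB = \langle \mB'', \mB' \rangle$, then $\tau_\mB = \tau_{\mB''}\tau_{\mB'} \ge \tau_{\mB'}$.
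\end{proof}

\begin{definition}
An admissible subcategory $\mB$ is \emph{narrow} if $\tau_\mB(\phi) < \phi+1$ for some $\phi \in \R$. Otherwise it is \emph{wide}.
\end{definition}

An admissible subcategory of a narrow one is narrow. A mutation conjugates $\tau_\mB$, so it preserves both properties. By \eqref{eq:total} and Proposition~\ref{prop:eta}, \emph{a semiorthogonal decomposition of $\Db(X)$ has at most one wide component}.

\begin{proposition}\label{prop:narrowexc}
Every narrow subcategory $\mB$ is generated by an exceptional collection.
\end{proposition}

\begin{proof}
The lengths of exceptional collections are bounded by $\rk K_0(X)$, so it suffices to find one exceptional object when $\mB \ne 0$. Consider general stable bundles $G$ whose phase $\phi$ satisfies $\tau_\mB(\phi) < \phi+1$. They have infinitely many slopes.

Suppose that $\tau_\mB(\phi) > \phi$ for one of them. Then $\RHom(T_\mB G, G)$ is concentrated in degree one. The map $\Ext^1(T_\mB G, G) \to \Ext^1(G,G) = \Bbbk$ is Serre dual to $\eta_G \neq 0$, so it is onto. By \eqref{eq:twist} the complex $\RHom(RG,RG) = \RHom(j^*RG, G)$ is nonzero and concentrated in degree zero. Any indecomposable summand of $RG$ is exceptional by Lemma~\ref{lem:rigid}.

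Otherwise each $\eta_G$ is an isomorphism, and the same formula gives $RG = 0$. Then for $M \in \mB$ the object $j^*M$ is orthogonal to stable bundles of different slopes, so it is zero. Thus all objects of $\mB$ have finite support. Let $x$ lie in the support of one of them. Every object of $\mB^\perp$ vanishes near $x$. Hence the projection of $\O$ to $\mB$ agrees with $\O$ near $x$, a contradiction.
\end{proof}

\section{Blocks and narrow subcategories}\label{sec:blocks}

\subsection{Mutations of blocks}
The group $\Gamma$ preserves the rank, degree and phase of an exceptional object.

\begin{definition}
A \emph{block} is a subcategory generated by a $\Gamma$-orbit of pairwise completely orthogonal exceptional objects. Its \emph{size} $m$ is the number of these objects. Its \emph{rank} $r$ is the absolute value of their rank.
\end{definition}

A block $\mE$ is indecomposable, $\rk_\Gamma \mE = 1$, and $N(\mE) = A_{m-1}$. A mutation of a block is a block. If the generators restrict to the class $v \in \Z^2$, then $T_\mE(y) = y - m\langle v, y \rangle v$.

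Fix a stable phase $\phi$, and let $y$ be the class of a stable object of that phase. The \emph{height} of a block is the integer $h = |\langle v, y \rangle|$. For $\phi = 1$ it is the rank. When $h > 0$ we shift the generators so that their phase lies in $(\phi-1, \phi)$. Then $h = \langle v, y \rangle$.

Let $\langle \mE_1, \mE_2 \rangle$ be semiorthogonal blocks of positive height, with phases $\phi_1, \phi_2$. We write $T_i, \tau_i$ for $T_{\mE_i}, \tau_{\mE_i}$. Put $\kappa = \langle v_1, v_2 \rangle$. This equals $\chi(V_1,V_2)$ for any generators $V_i \in \mE_i$. A direct computation gives
\begin{equation}\label{eq:quadratic}
\langle y, T_1T_2y \rangle = m_1h_1^2 + m_2h_2^2 - m_1m_2\kappa h_1h_2.
\end{equation}
The pair is an \emph{ascent} if $\phi_1 < \phi_2$, that is, if $\kappa > 0$. It is \emph{reduced} if neither of its two mutations decreases $h_1 + h_2$.

\begin{lemma}\label{lem:ascent}
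A reduced ascent satisfies
\begin{equation}\label{eq:reduced}
m_1m_2\kappa h_1h_2 \ge 2m_ih_i^2 \qquad (i = 1,2)
\end{equation}
and $\tau_1\tau_2(\phi) \ge \phi+1$. If $\tau_1\tau_2(\phi) = \phi+1$, then $m_1h_1^2 = m_2h_2^2$ and $m_1m_2\kappa^2 = 4$.
\end{lemma}

\begin{proof}
One mutation replaces $h_1$ by $|m_2\kappa h_2 - h_1|$. The other replaces $h_2$ by $|m_1\kappa h_1 - h_2|$. This gives \eqref{eq:reduced}, so \eqref{eq:quadratic} is nonpositive. Since $\tau_1\tau_2(\phi) > \phi$, we get $\tau_1\tau_2(\phi) \ge \phi+1$. In the case of equality \eqref{eq:quadratic} vanishes, so both inequalities \eqref{eq:reduced} are equalities.
\end{proof}

We call a reduced ascent \emph{tight} if $\tau_1\tau_2(\phi) = \phi+1$.

\begin{lemma}\label{lem:count}
Let $\mB = \langle \mE_1, \dots, \mE_n \rangle$, where the $\mE_i$ are blocks of positive height.
\begin{enumerate}
\item If exactly $a$ of the adjacent pairs are ascents, then $\tau_\mB(\phi) < \phi + a + 1$.
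\item If $p$ disjoint adjacent pairs are reduced ascents, then $\tau_\mB(\phi) \ge \phi + p$. Equality implies that $n = 2p$ and that these pairs are tight.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $a_i$ be the number of ascents in $\mE_i, \dots, \mE_n$, and put $b_i = \phi_i + a_i + 1$. Then $\phi < b_n \le \dots \le b_1$, and $\tau_i$ fixes $b_i$. By descending induction, $\tau_i \cdots \tau_n(\phi) < b_i$.

(2) Each chosen pair increases the points of $\phi + \Z$ by at least one, and each other block increases them strictly. All the maps involved are strictly increasing.
\end{proof}

\subsection{Decompositions of narrow subcategories}
In a narrow subcategory all ascents can be removed, and the result is canonical.

\begin{proposition}\label{prop:narrow}
An invariant narrow subcategory $\mB$ has a decomposition into blocks. Any two such decompositions are related by mutations.
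\end{proposition}

\begin{proof}
Choose an open interval $J$ with $\tau_\mB(\psi) < \psi' + 1$ for all $\psi, \psi' \in J$. Let $V, W \in \mB$ be exceptional with phases $\phi(V) < \phi(W)$ in $J$. By Lemma~\ref{lem:exceptional}(1), $\Hom(W, V[i]) = 0$ for $i \le 0$. For $i \ge 1$ this space is dual to $\Hom(V[i], S_\mB W)$, which vanishes by the same lemma and \eqref{eq:serre}. So exceptional objects of $\mB$ with distinct phases in $J$ form an exceptional collection, and only finitely many such phases occur. Choose a stable phase $\phi \in J$ different from all of them. Then all heights in $\mB$ are positive.

Given a decomposition of $\mB$ into blocks, minimize the sum of the heights in its mutation class. All adjacent pairs become reduced. Since $\tau_\mB(\phi) < \phi+1$, there are no ascents by Lemma~\ref{lem:count}(2). So the generators form a full exceptional collection of $\mB$ with
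\begin{equation}\label{eq:descending}
\phi > \phi(V_1) \ge \dots \ge \phi(V_s) > \phi - 1.
\end{equation}

We claim that all full exceptional collections satisfying \eqref{eq:descending} consist of the same objects. Members of equal phase are orthogonal by Lemma~\ref{lem:exceptional}(2). For the other pairs $i < l$, the complex $\RHom(V_i,V_l) = \RHom(j^*V_i, j^*V_l)$ is concentrated in degree one. So the $V_i$ are the simple objects of the heart of a bounded t-structure on $\mB$, namely of their extension closure \cite[\S 3]{Mac}. On $\Db(E)$ take the heart generated by the stable objects with phases in $(\phi-1, \phi]$. Then $j^*$ is t-exact and kills no nonzero object of the first heart. Hence the first heart is the preimage of the second, which proves the claim.

Thus two decompositions without ascents have the same blocks. They differ by permuting orthogonal blocks of equal phase, and such permutations are mutations.

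It remains to prove existence. By Proposition~\ref{prop:narrowexc} and the argument above for the trivial group, a collection satisfying \eqref{eq:descending} exists. Each $\gamma^*$ takes it to another such collection, so $\Gamma$ permutes the $V_i$. The orbits, ordered by decreasing phase, give a decomposition into blocks.
\end{proof}

In particular, an indecomposable narrow subcategory is a block. So a complete decomposition of $\Db(X)$ consists of blocks and at most one wide component.

\section{Decompositions of minimal rank}\label{sec:minimal}

\subsection{Minimizing the ranks}
In this subsection $\phi = 1$, so heights are ranks, and $y = (0,1)$.

\begin{lemma}\label{lem:tight}
If $\mP = \langle \mE_1, \mE_2 \rangle$ is a tight ascent, then $X$ has an invariant conic class $f$. Moreover, either $\rk N(\mP) \ge 2$, or the two blocks are $\langle \O(D) \rangle$ and $\langle \O(D+f) \rangle$ for an invariant class $D$.
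\end{lemma}

\begin{proof}
Let $w_i \in K_0(X)$ be the sum of the generators of $\mE_i$, and let $e_i$ be the degree of one generator. Thus $\kappa = r_1e_2 - r_2e_1$. By Lemma~\ref{lem:ascent}, $(m_1,m_2)$ is $(1,1)$, $(2,2)$, $(1,4)$ or $(4,1)$.

In the first case $\kappa = 2$ and $r_1 = r_2$. The class $\delta = w_2 - w_1$ has rank zero and $\chi(\delta,\delta) = 0$. So $f = c_1(\delta)$ has square zero, and its degree $2/r_1$ is even by adjunction. Hence $r_1 = 1$ and $f$ is a conic class.

In the other cases $\rk N(\mP) \ge 2$ and $\kappa = 1$. The ranks are then coprime, so $(r_1,r_2)$ is $(1,1)$, $(2,1)$ or $(1,2)$, respectively. Take $\delta = w_2 - w_1$, $w_2 - 2w_1$ or $2w_2 - w_1$. In each case $\delta$ has rank zero and degree two, and $\chi(\delta,\delta) = 0$. So $c_1(\delta)$ is an invariant conic class.
\end{proof}

\begin{lemma}\label{lem:oneblock}
Let $\mE$ be a block of size $m$ and rank $r > 0$. If $\mA = \mE^\perp$ is wide, then $dmr^2 \le 4$. In the case of equality, $\tau_\mA(\psi) = \psi+1$ for some stable phase $\psi$.
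\end{lemma}

\begin{proof}
We have $\psi + 1 \le \tau_\mA(\psi) < \psi+2$ for all $\psi$. The second inequality holds by \eqref{eq:total}, since $\tau_\mE$ fixes no integer. As $T_\mA T_\mE = T_X$, it follows that $\langle T_\mE z, T_Xz \rangle \le 0$ for all $z \in \R^2$. In the coordinates $a = \langle v, z \rangle$ and $b = \langle z, y \rangle$ we have $T_\mE z = z - mav$ and $T_Xz = z - dby$. So
\[
\langle T_\mE z, T_Xz \rangle = -ma^2 + dmr\,ab - db^2.
\]
This form is nonpositive exactly when $dmr^2 \le 4$. In the case of equality it has a nontrivial rational zero, which gives $\psi$.
\end{proof}

\begin{proposition}\label{prop:minimal}
Let $\Db(X) = \langle \mA, \mE_1, \dots, \mE_n \rangle$ with $n \ge 1$, where the $\mE_i$ are blocks and $\mA$ is zero or wide. After mutations we obtain a decomposition of the same form for which one of the following holds.
\begin{enumerate}
\item Some block has rank zero.
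\item $\mA = 0$, $n = 3$, and one block is generated by a single line bundle.
\item $\mA = 0$, $n = 4$, and $\langle \mE_1, \mE_2 \rangle$ and $\langle \mE_3, \mE_4 \rangle$ are tight ascents.
\item $\mA \ne 0$, $n = 2$, the pair $\langle \mE_1, \mE_2 \rangle$ is a tight ascent, and $\tau_\mA(1) = 2$.
\item $\mA \ne 0$, $n = 1$, and $0 < dm_1r_1^2 \le 4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Among the decompositions of this form in the mutation class, choose one with minimal $\sum r_i$. Assume that all ranks are positive. Put $\mE_{i+n} = \mE_i \otimes \omega^{-1}$. Any $n$ consecutive blocks, preceded by their orthogonal, form another minimal decomposition in the same class. So for $n \ge 2$ every pair $\langle \mE_i, \mE_{i+1} \rangle$ is reduced. The slopes satisfy $\mu_{i+n} = \mu_i + d$, so at least one pair is an ascent. Recall that $\tau_X(1) = 3$.

Let $\mA \ne 0$. For $n = 1$ apply Lemma~\ref{lem:oneblock}. For $n \ge 2$ renumber so that $\langle \mE_1, \mE_2 \rangle$ is an ascent. As $\mA$ is wide, $\tau_1 \cdots \tau_n(1) \le 2$. Now Lemma~\ref{lem:count}(2) gives (4).

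Let $\mA = 0$. By Lemma~\ref{lem:count}(1), any $n$ consecutive blocks contain at least two ascents. Hence there are at least three ascents per period, and $n \ge 3$. If $n \ge 4$, two of these ascents are disjoint, and Lemma~\ref{lem:count}(2) gives (3) after renumbering.

Finally let $n = 3$. Put $a_i = m_ir_i^2$ and $\sigma = a_1 + a_2 + a_3$. Since $T_Xy = y$, we have $\langle y, T_2T_3y \rangle = \langle y, T_1^{-1}y \rangle = -a_1$. By \eqref{eq:quadratic} the pair $\langle \mE_2, \mE_3 \rangle$ satisfies $m_2m_3\kappa r_2r_3 = \sigma$, so $\mu_3 - \mu_2 = \sigma/(a_2a_3)$. The same holds cyclically. Summing over a period and using \eqref{eq:reduced}, we get
\[
\sigma^2 = d\,a_1a_2a_3, \qquad \sigma \ge 2a_i.
\]
These conditions are symmetric, so assume $a_1 \le a_2 \le a_3$. Then $a_3 \le 2a_2$, and $\sigma^2 \le (2a_2+a_3)^2 \le 9a_2a_3$. Thus $da_1 \le 9$. By \eqref{eq:lattice}, $\rho = 1$ and $N(X)$ is a sum of lattices of type $A$. Hence $d \ge 5$ and $a_1 = 1$, which is (2).
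\end{proof}

\subsection{Wide subcategories}
We first forget the group and find exceptional objects in wide subcategories.

\begin{lemma}\label{lem:ranktwo}
Let $d = 1$, and let $V$ be an exceptional bundle of rank two. Then $c_1(V) \notin \Z K$, and $V^\perp$ contains a line bundle.
\end{lemma}

\begin{proof}
The degree of $V$ is odd. After twisting by a power of $\omega$ we have $c_1(V) = K + a$ with $a \in K^\perp$. Lemma~\ref{lem:exceptional}(1) gives $H^0(V) = 0$ and $H^2(V) = \Hom(V,\omega)^\vee = 0$. From $\chi(V,V) = 1$ and Riemann--Roch we get $\chi(V) = 1 + a^2/4$. So $a^2 \le -4$, and in particular $a \ne 0$.

Twisting by $D \in K^\perp$ changes $a$ by $2D$. Every class in $E_8/2E_8$ contains a vector of square at most four, so we can arrange $a^2 = -4$. Then $V$ is acyclic, that is, $\omega \in V^\perp$.
\end{proof}

\begin{proposition}\label{prop:geometric}
Every admissible subcategory of $\Db(X)$ is generated by an exceptional collection.
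\end{proposition}

\begin{proof}
Take $\Gamma$ trivial. We show by induction on the Picard rank that every nonzero admissible $\mA$ contains an exceptional object. By Proposition~\ref{prop:narrowexc} we may assume that $\mA$ is wide, and clearly we may assume $\mA \ne \Db(X)$. Then ${}^\perp\mA$ is narrow and has a full exceptional collection. Apply Proposition~\ref{prop:minimal}; this replaces $\mA$ by an equivalent category.

In case (1) we may twist by a power of $\omega$ so that the collection contains $\O_L(-1)$. By Orlov's formula \cite{Orl}, $\mA$ is equivalent to an admissible subcategory on the blow-down of $L$, and induction applies. In case (4), $\mA = \langle \O(D), \O(D+f) \rangle^\perp$ contains $\O(D-C)$, where $C$ is a section of the conic bundle. In case (5), either Lemma~\ref{lem:ranktwo} applies or $\mA = \O(D)^\perp$. The latter contains $\O(D-C)$ for any smooth rational curve $C$.
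\end{proof}

So the lengths of decompositions are bounded, and every decomposition has a complete refinement. The next two lemmas produce \emph{invariant} subcategories of a wide component.

\begin{lemma}\label{lem:parabolic}
Let $\mA$ be an invariant admissible subcategory with $\tau_\mA(\phi) = \phi+1$ for some stable phase $\phi$. If $\rk_\Gamma \mA \ge 3$, then $\mA$ is decomposable.
\end{lemma}

\begin{proof}
Measure heights with respect to $\phi$, and ignore $\Gamma$ for the moment. Choose a full exceptional collection of $\mA$ that begins with as many objects $U_1, \dots, U_s$ of phase $\phi$ as possible. All mutations of the remaining objects have positive heights. Minimize the sum of these heights. The twists along the $U_i$ fix $\phi + \Z$, so the remaining objects together move $\phi$ to $\phi+1$. By Lemma~\ref{lem:count} they form a single tight ascent $(V_1,V_2)$. By Lemma~\ref{lem:ascent} the two heights are equal and $\chi(V_1,V_2) = 2$.

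Let $\Lambda \subset K_0(\mA)$ be the sublattice of classes whose restriction to $E$ is proportional to $y$. It is $\Gamma$-stable, and $\chi$ is symmetric on it. The classes $[U_i]$ and $\delta = [V_2] - [V_1]$ form an orthogonal basis of $\Lambda$. So $\chi$ is positive semidefinite on $\Lambda$, with radical $\Z\delta$. Since $\rk \Lambda^\Gamma \ge 2$, there are $w \in \Lambda^\Gamma$ and $U = U_i$ with $\chi(w,U) \ne 0$.

Let $\gamma \in \Gamma$. By the Cauchy--Schwarz inequality, $|\chi(U, \gamma^*U)| \le 1$. The value $-1$ would put $[U] + [\gamma^*U]$ in the radical and give $2\chi(w,U) = 0$. So by Lemma~\ref{lem:exceptional} the object $\gamma^*U$ is isomorphic or orthogonal to $U$. The orbit of $U$ generates a block, which is a proper subcategory of $\mA$.
\end{proof}

\begin{lemma}\label{lem:elliptic}
Let $\rho \ge 2$, and let $\mE$ be a block with $0 < dmr^2 \le 3$. Then $\mA = \mE^\perp$ is decomposable.
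\end{lemma}

\begin{proof}
The block consists of line bundles $\O(D_1), \dots, \O(D_m)$. We claim that $\mA \simeq \O_Y^\perp$ for a del Pezzo surface $Y$. For $m = 1$ take $Y = X$. Otherwise $d = 1$. The classes $D_i - D_1$ with $i \ge 2$ have degree zero, square $-2$ and pairwise products $-1$. So the $L_i = D_i - D_1 - K$ are disjoint lines. Mutate the objects $\O(D_i)$, $i \ge 2$, into $\O(D_i - K)$, and twist by $\O(-D_1)$. This identifies $\mA$ with the orthogonal to
\[
\langle \O, \O(L_2), \dots, \O(L_m) \rangle = \langle \O_{L_2}(-1), \dots, \O_{L_m}(-1), \O \rangle.
\]
So we can take for $Y$ the blow-down of the $L_i$.

The group $\Gamma$ need not act on $Y$. But through the equivalence it acts on $K_0(\O_Y^\perp)$ by isometries of $\chi$. It acts trivially modulo the radical of the antisymmetrized form, since it does so on $K_0(\mA)$. So it preserves both summands in \eqref{eq:Operp} and is trivial on the second. Thus the action fixes the rank and acts on $c_1$ by isometries of $\Pic Y$ fixing $K_Y$. The invariants in $\Pic Y$ have rank $\rk_\Gamma \mA - 1 = \rho \ge 2$.

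Lemma~\ref{lem:cone} gives an orbit of disjoint lines $L$ or an invariant conic class $f$ on $Y$. The objects $\O_L(-1)$, or the object $\O(-f)$, correspond to orthogonal exceptional objects of $\mA$ whose classes are permuted by $\Gamma$. By Lemma~\ref{lem:exceptional} they generate an invariant subcategory, and it is proper.
\end{proof}

\begin{proposition}\label{prop:reduction}
Every complete decomposition of $\Db(X)$ can be mutated so that one of the following holds.
\begin{enumerate}
\item[(a)] One component is a block of rank zero.
\item[(b)] $\rho = 2$, and two components are $\langle \O(D) \rangle$ and $\langle \O(D+f) \rangle$ for a conic class $f$.
\item[(c)] $\rho = 1$, and one component is $\langle \O(D) \rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
The category $\Db(X)$ is decomposable because it contains $\langle \O \rangle$. So there is at least one block, and Proposition~\ref{prop:minimal} applies. Its cases (1) and (2) give (a) and (c).

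In case (3), $\rho = 2$ by \eqref{eq:lattice}, and $N(X) = D_{8-d}$ by Lemma~\ref{lem:tight}. This lattice is not an orthogonal sum of two lattices of rank at least two. So one of the two pairs gives (b).

In case (4), Lemma~\ref{lem:parabolic} gives $\rho = \rk_\Gamma \mA \le 2$. There is an invariant conic class, so $\rho = 2$ and $N(X) = D_{8-d}$. If $N(\mA)$ were zero, $\Gamma$ would act trivially on $K_0(\mA)$. It would then fix every exceptional object of $\mA$, and $\mA$ would be decomposable. Hence $N(\mA) \ne 0$. So the other summand of $D_{8-d}$ has rank at most one, and Lemma~\ref{lem:tight} gives (b).

In case (5), $\rk_\Gamma \mA = \rho + 1$. Lemmas~\ref{lem:oneblock}, \ref{lem:parabolic} and~\ref{lem:elliptic} force $\rho = 1$. As $d \le 4$, the lattice $N(X)$ has no orthogonal summand of type $A$, so $m_1 = 1$. If $r_1 = 2$, then $d = 1$ and the first Chern class of the generator lies in $\Pic(X)^\Gamma = \Z K$. This contradicts Lemma~\ref{lem:ranktwo}. So $r_1 = 1$, which is (c).
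\end{proof}

\section{Classification of decompositions}\label{sec:classification}

\subsection{Uniqueness up to mutation}
It remains to compare the outcomes of Proposition~\ref{prop:reduction}.

\begin{lemma}\label{lem:small}
An invariant admissible subcategory $\mB$ with $\rk_\Gamma \mB \le 2$ is narrow or indecomposable. In both cases its complete decompositions form one mutation class.
\end{lemma}

\begin{proof}
Suppose that $\mB = \langle \mB_1, \mB_2 \rangle$ with nonzero invariant components. By averaging, the image of $K_0(\mB_i)$ in $\Z^2$ has rank at most $\rk_\Gamma \mB_i$. It is nonzero by Proposition~\ref{prop:geometric}, so it has rank one. Thus all exceptional objects of $\mB_i$ have the same phase $\phi_i$ modulo $\Z$, and $\tau_{\mB_i}$ fixes $\phi_i + \Z$. Then $\tau_\mB(\phi_2) = \tau_{\mB_1}(\phi_2) < \phi_2 + 1$, so $\mB$ is narrow. The last claim follows from Proposition~\ref{prop:narrow}.
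\end{proof}

\begin{theorem}\label{thm:equivariant}
In Setting~\textup{\ref{set}}, any two complete decompositions of $\Db(X)$ are related by mutations.
\end{theorem}

\begin{proof}
We use induction on $\rk \Pic X$. Call an invariant admissible subcategory $\mC$ \emph{determining} if each of $\mC$ and $\mC^\perp$ has only one mutation class of complete decompositions. In that case the complete decompositions of $\Db(X)$ in which some components generate $\mC$ all lie in one mutation class, denoted by $[\mC]$. For determining subcategories we have the following rules:
\begin{itemize}
\item $[\mC] = [\mC']$ if $\mC$ and $\mC'$ are nested or semiorthogonal;
\item $[\mC \otimes \omega] = [\mC]$ and $[\langle \mC_1, \mC_2 \rangle] = [\langle \mC_2, \mC_1 \otimes \omega^{-1} \rangle]$.
\end{itemize}

\emph{Step 1: $\rho = 1$.} Every invariant line bundle is determining by Lemma~\ref{lem:small}. By Proposition~\ref{prop:reduction}, every mutation class has the form $[\O(D)]$; case (a) cannot occur, since an orbit of disjoint lines has negative square. If $\Pic(X)^\Gamma = \Z K$, then $[\O(D)] = [\O]$. Otherwise $X$ is $\P^2$ or $\P^1 \times \P^1$. For the ample generator $H$ of $\Pic(X)^\Gamma$ the pair $(\O(D), \O(D+H))$ is then exceptional, and again all the classes agree.

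\emph{Step 2: the class of an extremal ray.} From now on $\rho \ge 2$. We attach a mutation class $[\mathsf{R}]$ to each extremal ray $\mathsf{R}$ of Lemma~\ref{lem:cone}.

Let $\mathsf{R}$ come from an orbit of disjoint lines $L_i$, with contraction $X \to Y$. The blocks $\mL_a = \langle \O_{L_i}(a) \rangle_i$ differ by powers of $\omega$, and ${}^\perp\mL_{-1}$ is the pullback of $\Db(Y)$. By induction they are determining. Put $[\mathsf{R}] = [\mL_a]$. Every block of rank zero arises in this way.

Let $\mathsf{R}$ come from a conic class $f$, so that $\rho = 2$. For invariant $D$ the subcategory $\mP_D = \langle \O(D), \O(D+f) \rangle$ is determining by Lemma~\ref{lem:small}. It is a twist of the pullback of $\Db(\P^1)$. So $[\mP_D]$ depends only on $D$ modulo $K$ and $f$, that is, on the parity of $D \cdot f$. If there is a singular fiber, its two components have the same intersection with $D \in \Q K + \Q f$, so $D \cdot f$ is even. Otherwise $X$ is a $\P^1$-bundle and $\Gamma$ acts trivially on $\Pic X$. Then $\mP_D$ and $\mP_{D+C}$ are semiorthogonal for a section $C$. In both cases $[\mathsf{R}] := [\mP_D]$ does not depend on $D$.

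By Proposition~\ref{prop:reduction}, every mutation class is some $[\mathsf{R}]$. The edge graph of a polytope is connected. So it suffices to prove $[\mathsf{R}] = [\mathsf{R}']$ when $\mathsf{R}$ and $\mathsf{R}'$ span a two-dimensional face.

\emph{Step 3: $\rho \ge 3$.} The rays come from orbits $\{L_i\}$ and $\{L_l'\}$. If all these lines are disjoint, the two blocks are orthogonal and we are done. Suppose that $L_1$ meets $L_1'$, and let $H \ne 0$ be an invariant nef class vanishing on the face. By the Hodge index theorem, $f = L_1 + L_1'$ has square zero and is proportional to $H$. So $f$ is an invariant conic class, and the second orbit is $\{f - L_i\}$. Consider the three semiorthogonal blocks
\[
\langle \O \rangle, \qquad \langle \O(L_i) \rangle_i, \qquad \langle \O(f) \rangle.
\]
The left mutation of the middle block is $\langle \O_{L_i}(-1) \rangle_i$, and its right mutation is $\langle \O_{f-L_i} \rangle_i$. Hence $[\mathsf{R}] = [\mathsf{R}']$.

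In the remaining steps $\rho = 2$. There are exactly two rays. By Lemma~\ref{lem:small}, any two semiorthogonal blocks generate a determining subcategory.

\emph{Step 4: $\rho = 2$ and $d \ge 5$.} The category $\O^\perp$ is narrow by Lemma~\ref{lem:oneblock}. So $\langle \O \rangle$ is determining, and $[\mathsf{R}] = [\O] = [\mathsf{R}']$.

\emph{Step 5: $\rho = 2$ and $d \le 2$.} Let $\mE \subset \O^\perp$ be the block $\mL_{-1}$ or $\langle \O(-f) \rangle$, according to the type of $\mathsf{R}$. Define $\mE'$ likewise for $\mathsf{R}'$. Let $\mathsf{S}$ be the Serre functor of $\O^\perp$. Then $[\mathsf{R}] = [\langle \mathsf{S}^k\mE, \O \rangle]$ for every $k$.

The functor $\mathsf{S}$ acts trivially on the first summand of \eqref{eq:Operp}. By \eqref{eq:serre} it acts on the second as $T_XT_{\langle \O \rangle}^{-1}$, which has determinant one and trace $2-d$. Take $k = 3$ for $d = 1$ and $k = 2$ for $d = 2$. Then $\mathsf{S}^k$ is $-1$ on the second summand. So $-\mathsf{S}^k$ preserves the rank and acts on $c_1$ by the isometry that fixes $K$ and negates $K^\perp$. This isometry commutes with $\Gamma$ and exchanges the two rays. By Lemma~\ref{lem:exceptional}, $\mathsf{S}^k\mE = \mE'$.

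\emph{Step 6: $\rho = 2$ and $d = 3, 4$.} If $\mathsf{R}$ is spanned by a single line $L$, then $\mathsf{R}'$ is spanned by the conic class $-K-L$ for $d = 3$, and by the five lines meeting $L$ for $d = 4$. Exchanging the rays, we may assume that $\mathsf{R}$ is not spanned by a single line.

If $\mathsf{R}$ defines a birational contraction $X \to Y$, then $Y$ has invariant Picard rank one. The surface $\mathbb{F}_1$ and the surface of degree seven each have a distinguished line. So $Y$ is $\P^2$, or $\P^1 \times \P^1$, or has degree six, or has degree five with $d = 3$. Define classes $D_i$ as follows:
\begin{itemize}
\item the class $f$, if $\mathsf{R}$ is spanned by a conic class $f$;
\item the pullback $H$ of the hyperplane class, if $Y = \P^2$;
\item the pullbacks of the two, three or five conic classes of $Y$, otherwise.
\end{itemize}
In the last case $D_i \cdot D_l = 1$ for $i \ne l$. These classes are linearly independent, so they form a single orbit. In all cases the $\O(-D_i)$ generate a block in $\O^\perp$. With $D_i' = -K - D_i$ we get
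\[
[\mathsf{R}] = [\langle \{\O(-D_i)\}, \O \rangle] = [\mC], \qquad \text{where } \mC = \langle \O, \{\O(D_i')\} \rangle.
\]
Each $D_i'$ is positive on $\mathsf{R}$. We check that $[\mC] = [\mathsf{R}']$.

Suppose that $d = 3$ and the $D_i$ are conic classes, or that $d = 4$ and $Y = \P^2$. Then the $D_i'$ are disjoint lines. They span $\mathsf{R}'$, and $\mC$ contains the sheaves $\O_{D_i'}(-1)$.

Suppose that $d = 3$ and $Y = \P^2$. Then $\mathsf{R}'$ contracts the other half of a double-six, with hyperplane class $H' = -2K-H$. So $[\mathsf{R}'] = [\langle \O, \O(H') \rangle] = [\langle \O(K+H'), \O \rangle]$. The last subcategory is $\mC$, since $K + H' = -K-H$.

Suppose that $d = 4$ and the $D_i$ are conic classes. Then so are the $D_i'$. If there is only one, it spans $\mathsf{R}'$ and we are done. Otherwise let $L_1, L_2, \dots$ be the lines contracted by $\mathsf{R}$. For $Y = \P^1 \times \P^1$ put $L' = D_1 + D_2 - L_1 - L_2 - L_3$. For $Y$ of degree six put $L' = H - L_1 - L_2$, where $H$ is the hyperplane class of a blow-down $Y \to \P^2$. In both cases $L'$ is a line orthogonal to all $D_i'$. So the invariant class $\sum D_i'$ is nef and big but not ample, and it must vanish on $\mathsf{R}'$. Thus $\mathsf{R}'$ defines a birational contraction, and $\mC$ is pulled back from its target. Hence $[\mC] = [\mathsf{R}']$.
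\end{proof}

\subsection{Arbitrary fields}\label{ssec:fields}
Let $S$ be a del Pezzo surface over a field $k$ with algebraic closure $\Bbbk$. Put $X = S_\Bbbk$ and $\Gamma = \operatorname{Aut}(\Bbbk/k)$. Then $\rho$ is the Picard rank of $S$.

\begin{lemma}\label{lem:descent}
Base change is a bijection from the admissible subcategories of $\Db(S)$ to the invariant admissible subcategories of $\Db(X)$. It respects inclusions and orthogonals.
\end{lemma}

\begin{proof}
A semiorthogonal decomposition $\langle \mA_0, \mB_0 \rangle$ of $\Db(S)$ induces an invariant one $\langle \mA, \mB \rangle$ of $\Db(X)$, whose components are generated by pullbacks \cite{Kuz11}. The categories $\mA_0$ and $\mB_0$ consist of the objects whose pullbacks lie in $\mA$ and $\mB$.

Conversely, given an invariant decomposition $\langle \mA, \mB \rangle$, define $\mA_0$ and $\mB_0$ by this rule. They are semiorthogonal by flat base change. Let $M \in \Db(S)$. The projection triangle of $M_\Bbbk$ is defined over a finite extension $l/k$. Push it forward from $S_l$ to $S$. For any object of $\Db(S_l)$, the pullback to $X$ of its pushforward is an iterated extension of its $\Gamma$-conjugates. So we obtain a triangle for $M^{\oplus [l:k]}$ with outer terms in $\mB_0$ and $\mA_0$. Such triangles are functorial, so the summand $M$ has one as well. Hence $\Db(S) = \langle \mA_0, \mB_0 \rangle$, and its base change is $\langle \mA, \mB \rangle$.
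\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
The bijection of Lemma~\ref{lem:descent} matches decompositions, refinements and mutations. Complete refinements exist by Proposition~\ref{prop:geometric}, and Theorem~\ref{thm:equivariant} gives their uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:factors}}]
Let $\mB_0 \ne 0$ be admissible. Its base change $\mB$ contains an exceptional sheaf $V$, defined over a finite extension of $k$. The pushforward $M \in \mB_0$ of that sheaf has positive rank or positive degree. So $K_0(\mB_0) \ne 0$. Pushing forward in the same way shows that $\rk K_0(\mB_0) \ge \rk_\Gamma \mB$.

If $\mB$ is a block, then $M_\Bbbk$ is a direct sum of its generators. So $M$ generates $\mB_0$, and $\RHom(M,M)$ is a semisimple algebra in degree zero. Being indecomposable, $\mB_0$ is the derived category of a division algebra.

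By Orlov's formula, $\Db(S)$ decomposes into $\Db(S_0)$ and components corresponding to blocks of rank zero. So by Theorem~\ref{thm:main} it suffices to exhibit one complete decomposition when $S = S_0$. If $d \ge 5$, then $\O^\perp$ is narrow and decomposes into blocks. Let $d \le 4$. By minimality and Lemma~\ref{lem:cone}, either $\rho = 1$, or $\rho = 2$ and there is an invariant conic class $f$. Put $\mA = \O^\perp$ in the first case and $\mA = \langle \O, \O(f) \rangle^\perp = \ker\pi_*$ in the second. Then $\rk_\Gamma \mA = 2$, and $N(\mA) = N(X)$ is not a sum of lattices of type $A$. So $\mA$ is not narrow, and it is indecomposable by Lemma~\ref{lem:small}. Its form over $k$ has Grothendieck group of rank at least two, so it is not the derived category of a division algebra.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:AB}}]
We have just seen that $\langle \O_S^\perp, \O_S \rangle$ is complete. The components of its mutations are exactly the subcategories $\langle \omega_S^i \rangle$ and $\langle \omega_S^i \rangle^\perp$. Now apply Theorem~\ref{thm:main}.
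\end{proof}

\begin{thebibliography}{Kuz17}

\bibitem[Add16]{Add} N.~Addington, \emph{New derived symmetries of some hyperk\"ahler varieties}, Algebr. Geom. \textbf{3} (2016).

\bibitem[AB18]{AB} A.~Auel and M.~Bernardara, \emph{Semiorthogonal decompositions and birational geometry of del Pezzo surfaces over arbitrary fields}, Proc. Lond. Math. Soc. \textbf{117} (2018).

\bibitem[BBS14]{BBS} C.~B\"ohning, H.-C.~Graf von Bothmer and P.~Sosna, \emph{On the Jordan--H\"older property for geometric derived categories}, Adv. Math. \textbf{256} (2014).

\bibitem[BK89]{BK} A.~Bondal and M.~Kapranov, \emph{Representable functors, Serre functors, and mutations}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{53} (1989).

\bibitem[CB93]{CB} W.~Crawley-Boevey, \emph{Exceptional sequences of representations of quivers}, CMS Conf. Proc. \textbf{14} (1993).

\bibitem[Dol12]{Dol} I.~Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge University Press, 2012.

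\bibitem[Ela26]{Ela} A.~Elagin, \emph{A categorical Torelli theorem for quartic del Pezzo surfaces}, arXiv:2603.26579.

\bibitem[ESS25]{ESS} A.~Elagin, J.~Schneider and E.~Shinder, \emph{Atomic decompositions for derived categories of $G$-surfaces}, preprint, 2025.

\bibitem[HLS16]{HLS} D.~Halpern-Leistner and I.~Shipman, \emph{Autoequivalences of derived categories via geometric invariant theory}, Adv. Math. \textbf{303} (2016).

\bibitem[Isk79]{Isk} V.~Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979).

\bibitem[KN98]{KN} B.~Karpov and D.~Nogin, \emph{Three-block exceptional collections over del Pezzo surfaces}, Izv. Math. \textbf{62} (1998).

\bibitem[Kra24]{Krah} J.~Krah, \emph{A phantom on a rational surface}, Invent. Math. \textbf{235} (2024).

\bibitem[KO94]{KO} S.~Kuleshov and D.~Orlov, \emph{Exceptional sheaves on del Pezzo surfaces}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{58} (1994).

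\bibitem[Kuz11]{Kuz11} A.~Kuznetsov, \emph{Base change for semiorthogonal decompositions}, Compos. Math. \textbf{147} (2011).

\bibitem[Kuz13]{Kuz13} A.~Kuznetsov, \emph{A simple counterexample to the Jordan--H\"older property for derived categories}, arXiv:1304.0903.

\bibitem[Kuz16]{Kuz16} A.~Kuznetsov, \emph{Derived categories view on rationality problems}, Lecture Notes in Math. \textbf{2172}, Springer, 2016.

\bibitem[Kuz17]{Kuz17} A.~Kuznetsov, \emph{Exceptional collections in surface-like categories}, Sb. Math. \textbf{208} (2017).

\bibitem[Mac07]{Mac} E.~Macr\`i, \emph{Stability conditions on curves}, Math. Res. Lett. \textbf{14} (2007).

\bibitem[Orl93]{Orl} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. \textbf{41} (1993).

\bibitem[Per18]{Per} M.~Perling, \emph{Combinatorial aspects of exceptional sequences on (rational) surfaces}, Math. Z. \textbf{288} (2018).

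\bibitem[Pir23]{Pir} D.~Pirozhkov, \emph{Admissible subcategories of del Pezzo surfaces}, Adv. Math. \textbf{424} (2023); arXiv:2006.07643.

\bibitem[Pol03]{Pol} A.~Polishchuk, \emph{Abelian varieties, theta functions and the Fourier transform}, Cambridge University Press, 2003.

\bibitem[Rin94]{Rin} C.~M.~Ringel, \emph{The braid group action on the set of exceptional sequences of a hereditary Artin algebra}, Contemp. Math. \textbf{171} (1994).

\end{thebibliography}

\end{document}
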